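\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\title[Unstable disks and the $C^r$ closing lemma]
      {Unstable disks and the $C^r$ closing lemma for measures of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Theorem}
\newtheorem*{mainc}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\begin{abstract}
We prove that every ergodic measure with positive entropy of a $C^r$-generic diffeomorphism, $2\leq r\leq\infty$, is a limit of periodic measures. This holds in every dimension, and also among volume-preserving or symplectic diffeomorphisms. It gives the $C^r$ closing lemma for conservative partially hyperbolic diffeomorphisms with center of any dimension, and periodic orbits near every Lyapunov stable set with a strong unstable bundle of a $C^r$-generic diffeomorphism.
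\end{abstract}

\maketitle

\section{Introduction}

\noindent
Whether a recurrent orbit can be made periodic by a small perturbation is one of the oldest questions about generic dynamical systems. Pugh \cite{p} answered it in the $C^1$ topology, Pugh and Robinson \cite{pr} did the same for conservative systems, and Ma\~n\'e \cite{M} showed that the periodic orbit can be required to follow the given one. As a consequence, every ergodic measure of a $C^1$-generic diffeomorphism is a limit of periodic measures \cite{M}, \cite{abc}. In the $C^r$ topology, $r\geq2$, the question is the tenth problem in Smale's list \cite{s}. There Gutierrez \cite{g} showed that local perturbations need not suffice, and Herman \cite{h2} found a counterexample among Hamiltonian flows. For area-preserving maps of surfaces a positive answer was obtained by symplectic methods \cite{ai}, \cite{cpz}, \cite{eh}.

In higher dimensions one tries to take advantage of some hyperbolicity. Katok \cite{k} proved that the support of a hyperbolic measure is accumulated by periodic orbits, and on surfaces this applies to all ergodic measures with positive entropy. Zero Lyapunov exponents change the picture, for Herman \cite{h1} constructed a minimal diffeomorphism with positive entropy on a $4$-manifold. Xia and Zhang \cite{xz} obtained the $C^r$-generic density of periodic points for partially hyperbolic symplectic diffeomorphisms which have two-dimensional center and are close to a product. Gan and Shi \cite{gs} proved the $C^r$ closing lemma for partially hyperbolic diffeomorphisms with one-dimensional center, conservative or not (see also \cite{sw}). To our knowledge the problem has remained open for general centers of dimension two or more, even in the conservative case.

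In this paper we show that, generically, positive entropy alone is enough. No domination is assumed and there is no restriction on the number of zero exponents. In particular, we settle the $C^r$ closing problem for conservative partially hyperbolic diffeomorphisms. The precise statements require a few definitions.

Throughout, $M$ is a closed manifold of dimension $d\geq2$ and $2\leq r\leq\infty$. We denote by $\D^r$ any of the following spaces, with the $C^r$ topology: all the $C^r$ diffeomorphisms of $M$, those preserving a given smooth volume, or those preserving a given smooth symplectic form. The last two cases are called {\em conservative}. Each $\D^r$ is a Baire space, and a property is {\em $C^r$-generic} if it holds on a countable intersection of open and dense subsets.

All measures are Borel probabilities and their convergence is in the weak* topology. A {\em periodic measure} is an invariant measure carried by a single periodic orbit. The entropy of an invariant measure $\mu$ of $f$ is denoted by $h(f,\mu)$.

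\begin{main}
For a $C^r$-generic $f\in\D^r$, every ergodic measure $\mu$ with $h(f,\mu)>0$ is a limit of periodic measures of $f$.
\end{main}

Our argument has some resemblance to the way Arbieto, Morales and Santiago \cite{ams} study the attractors of $C^1$-generic flows. They follow unstable manifolds instead of orbits: a Lyapunov stable set contains the unstable manifolds of its points, and these stretch across any small box they enter, so they cannot miss an obstacle placed across the box. In \cite{ams} this yields a contradiction, after the periodic orbits have been supplied by Pugh's lemma. We use the same property of Lyapunov stable sets in item (3) of the Corollary below. In the Theorem, unstable disks supply the periodic orbits. The iterates of an unstable disk stretch along every sufficiently regular orbit segment which starts near it, and positive entropy provides many such segments with almost the same endpoints. We place sparse random obstacles, each of them a tiny translation. Some segment then meets exactly one obstacle, which displaces the disk by the amount we want. A bounded number of these corrections turns an ordinary return into one so close that it can be closed in the $C^r$ topology.

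Steering an unstable disk by the choice of a branch is also the mechanism of the blenders of Bonatti and D\'iaz \cite{bd}, and the use of independent random perturbations on many branches goes back to Moreira and Yoccoz \cite{my} and Tsujii \cite{t}. The closest argument we know is sketched in the announcement \cite[Section 2]{yy}. There positive entropy and sparse random perturbations at every scale, chosen before the measure, are used to exclude aperiodic classes with one-dimensional center in the $C^1$ topology. We do not rely on it. The Theorem says nothing about measures of zero entropy, so Smale's problem in its full generality is not solved here.

The variational principle and the Theorem imply that a $C^r$-generic diffeomorphism with positive topological entropy has infinitely many periodic orbits. We give two further applications. An invariant splitting $T_\Lambda M=E\oplus F$ into nonzero bundles over a compact invariant set $\Lambda$ is {\em dominated} if, for some $n\geq1$,
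$$
\|Df^n|E_x\|\cdot\|Df^{-n}|F_{f^n(x)}\|\leq\tfrac12,\quad\quad\forall x\in\Lambda.
$$
If moreover $F$ is uniformly expanded we call it a {\em strong unstable bundle}. Partially hyperbolic diffeomorphisms have a dominated splitting over $M$. The set $\Lambda$ is {\em Lyapunov stable} if each neighborhood of it contains the forward orbit of a smaller neighborhood.

\begin{mainc}
\begin{enumerate}
\item In the conservative cases, almost every point with a positive Lyapunov exponent of a $C^r$-generic $f$ lies in the closure of the periodic points. If this $f$ has a dominated splitting over $M$, its periodic points are dense.
\item If $f$ is any conservative $C^r$ diffeomorphism with a dominated splitting over $M$ and $x\in M$, then $x$ is periodic for some $g\in\D^r$ arbitrarily $C^r$ close to $f$.
\item For a $C^r$-generic $f$, every neighborhood of a Lyapunov stable set with a strong unstable bundle contains infinitely many periodic orbits.
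\end{enumerate}
\end{mainc}

\section{Proof}

\noindent
We embed $M$ smoothly in some $\R^{\bar d}$ and measure distances there. Balls $B(x,\rho)$ are taken in $M$, and $\pi$ is the nearest point projection from a tubular neighborhood onto $M$. Along an orbit $x_i=F^i(x_0)$ of a diffeomorphism $F$ we write
$$
T_i=D(F\circ\pi)(x_i)\quad\mbox{ and }\quad T_{j,i}=T_{j-1}\cdots T_i\quad(i\leq j).
$$
Thus $T_i$ is $DF$ on $T_{x_i}M$ and vanishes on the normal space. By $T_{j,i}^{-1}$ we mean $DF^{i-j}$ on $T_{x_j}M$. If $P$ is a linear projection of $\R^{\bar d}$ we put $Q=I-P$. If $\A$ is a partition, $\A^t(x)$ is the atom of $\A\vee\cdots\vee g^{-(t-1)}\A$ containing $x$.

The first lemma collects the ergodic theory we need.

\begin{lemma}
\label{l1}
Let $g$ be a $C^2$ diffeomorphism such that $g$ and $g^{-1}$ are $L$-Lipschitz, and put $\ell=1+\log L$. Let $\mu$ be ergodic with $h(g,\mu)>a>0$. Denote by $P(x)$ the projection onto the sum of the Oseledets spaces with positive exponent, along the other ones and the normal space. There are $\lambda>0$ and a finite partition $\A$ such that the following holds for every $\varepsilon>0$ and almost every $x$, with $x_i=g^i(x)$.
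\begin{enumerate}
\item[(a)] There is $C(x)$ such that, for $0\leq i\leq j$,
$$
\|T_{j,i}Q(x_i)\|\leq C(x)e^{\varepsilon j}\quad\mbox{ and }\quad\|T_{j,i}^{-1}P(x_j)\|\leq C(x)e^{\varepsilon j-\lambda(j-i)}.
$$
\item[(b)] There is a disk $W^u_{loc}(x)$ of class $C^{1+3/4}$, tangent at $x$ to $\im P(x)$, whose points satisfy $|g^{-j}(y)-g^{-j}(x)|\leq C(x)e^{-\lambda j}|y-x|$ for $j\geq0$. Its size, its $C^{1+3/4}$ norm and $C(x)$ are uniform on sets of measure arbitrarily close to $1$.
\item[(c)] For all large $t$ one has $\mu(\A^t(x))\leq e^{-at}$, $B(x,e^{-\ell t})\subset\A^t(x)$ and $x_i\notin B(x,e^{-\ell t})$ for $0<|i|\leq e^{at}$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a positive exponent by Ruelle's inequality. Items (a) and (b) are the Oseledets--Pesin estimates and the unstable manifold theorem \cite{bp}, \cite{ru}.

For (c) we argue as in \cite{stv}. Let $\A$ be cut out by a grid of cubes so small that the entropy of $\A$ exceeds $a$. After a typical translation of the grid, the $\eta$-neighborhood of its walls has measure $O(\eta)$. The first assertion is the Shannon--McMillan--Breiman theorem. The points whose first $t$ iterates come $e^{-t}$-close to a wall have measure $O(te^{-t})$, so the second one follows from the Borel--Cantelli lemma. By the theorem of Ornstein and Weiss \cite{ow}, $t^{-1}\log\min\{i\geq1:x_i\in\A^t(x)\}$ converges almost surely to the entropy of $\A$. This gives the third assertion for $i>0$. For $i<0$ replace $g$ by $g^{-1}$.
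\end{proof}

Next we describe the perturbations. Fix $f\in\D^r$, an integer $2\leq R\leq r$ and $0<a<1$. Take a finite atlas in which the volume or symplectic form, if any, is the standard one, and assign to each $c\in M$ a chart containing a ball of uniform size around $c$. For small $\rho$ and $v\in\R^d$ with $|v|\leq\rho^{R+1}$ there is $\tau_{c,\rho,v}\in\D^\infty$ which is the identity outside $B(c,4\rho)$, is the translation by $v$ in that chart on $B(c,2\rho)$, moves points by $O(|v|)$, and satisfies
\begin{equation}
\label{eq1}
d_{C^R}(\tau_{c,\rho,v},id)=O(|v|\rho^{-R}).
\end{equation}
Indeed, it suffices to cut off the constant field $v$ between the radii $3\rho$ and $4\rho$ and take the time-one map. In the conservative cases one cuts off a linear potential or Hamiltonian of $v$.

Choose $L$ such that $f$ and $f^{-1}$ are $L/2$-Lipschitz and define
$$
\ell=1+\log L,\qquad\theta=\frac{a}{100\,d\,\ell\,(R+2)}\leq\frac1{800},
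$$
$$
\rho_k=e^{-k},\qquad\delta_k=\rho_k^{R+2},\qquad k^+=\lfloor(1+\theta)k\rfloor.
$$
Notice that $\delta_k^{1-\theta}\leq\rho_k^{R+1}$ and $\delta_{k^+}\geq\delta_k^{1+\theta}$. When $k$ is understood we write $\rho=\rho_k$, $\delta=\delta_k$ and $K=\delta^{-\theta/10}$. The constants $C$ and $O(\cdot)$ never depend on $k$, and all inequalities are meant for $k$ large.

Let $\N_k$ be a maximal $\rho_k$-separated subset of $M$, whose points will be called {\em centers}. A {\em layer of level $k$} is the following random diffeomorphism. Each center $c$ is declared {\em active} with probability $\delta^\theta$ and receives a vector $v_c$ uniformly distributed in the ball of radius $\delta^{1-\theta}$ of $\R^d$, all these choices being independent. The layer is the composition, in a fixed order, of the maps $\tau_{c,\rho,v_c}$ with $c$ active. Only a bounded number of these maps act near any given point. So, the layer moves points by much less than $\rho$, and by (\ref{eq1}) it is at $C^R$ distance $O(\rho)$ from the identity.

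For each $k\geq k_0$ we take $k$ layers of level $k$, all of them independent. We list them by increasing level as $\tau_1,\tau_2,\dots$ and set
$$
g=\lim_{i\to\infty}f\circ\tau_i\circ\cdots\circ\tau_1.
$$
The maps on the right belong to $\D^r$ and will be called the {\em truncations} of $g$. Since $\sum ke^{-k}<\infty$ they converge in the $C^R$ topology. If $k_0$ is large, every ordered composition of layers is as $C^R$ close to the identity as we please. In particular, we can assume that these compositions and their inverses are $2$-Lipschitz with uniformly bounded $C^2$ norms.

Given a layer $\tau$, we denote by $G$ the composition of the preceding layers and by $\hat g$ the map obtained from $g$ by omitting $\tau$. Both are independent of $\tau$ and
$$
g=\hat g\circ G^{-1}\circ\tau\circ G.
$$
A center $c$ of this layer {\em touches} a point $x$ if $|G(x)-c|\leq6\rho$. If no active center touches $x$, then $g=\hat g$ on $B(x,\rho/2)$.

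The measure to be approximated will depend on $g$, so it might concentrate on the active centers of a given layer. The reason for taking many layers at each level is that it cannot do so for all of them.

\begin{lemma}
\label{l2}
For every $q\in\mathbb{N}$ there is $J$ such that, almost surely, the following holds for all large $k$ and all $x\in M$. At most $J$ layers of level $k$ have an active center touching one of the points $g^i(x)$, $0\leq i<qk$.
\end{lemma}

\begin{proof}
Put $n=qk$, condition on the layers of the other levels, and fix $x^*\in M$. We compute the first $n$ iterates of $x^*$ step by step. Just before applying a layer of level $k$, we examine its centers within $7\rho$ of the current point. This determines the image of that point. At most $Ckn$ centers are examined, and each new one is active with probability $\delta^\theta$ independently of what has been seen. Hence we find more than $J$ active centers with probability at most $(Ckn\delta^\theta)^J$.

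Let $x^*$ range over a $\frac12\rho L^{-n}$-dense set with at most $e^{Ck}$ points. A center touching one of the first $n$ iterates of any $x\in M$ is examined for the nearest $x^*$. For $J$ large we have $e^{Ck}(Ckn\delta^\theta)^J\leq e^{-k}$, and the Borel--Cantelli lemma applies.
\end{proof}

We now introduce the orbit segments along which disks will be pushed.

\begin{definition}
\label{d1}
A $k$-segment of length $n$ of a diffeomorphism $F$ is an orbit $x_0,\dots,x_n$ together with projections $P_0,\dots,P_n$ of the same rank such that $\im P_i\subset T_{x_i}M$, $T_iP_i=P_{i+1}T_i$ and, for $0\leq i\leq j\leq n$,
\begin{equation}
\label{eq2}
\|T_{j,i}Q_i\|\leq K,\qquad\|T_{j,i}^{-1}P_j\|\leq K,\qquad\|T_{n,0}^{-1}P_n\|\leq\delta.
\end{equation}
A graph of radius $s$ at $(x,P)$ is a subset of $M$ of the form
$$
\{x+w+\varphi(w):w\in\im P,\ |w|\leq s\},
$$
where $\varphi$ takes values in $\ker P$. It is a $k$-disk if $s=\delta$, $|\varphi(0)|\leq\delta$ and $\lip\varphi\leq\delta^{1/2}$. We call $\varphi(0)$ its offset.
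\end{definition}

Divide the pairs $(x,P)$ with $x\in M$ and $\|P\|\leq\delta^{-1}$ into {\em cells} of diameter at most $\delta^3$. We shall use the following {\em change of base}. Suppose that $(x,P)$ and $(\tilde x,\tilde P)$ lie in the same cell and $\|P\|,\|\tilde P\|\leq K$. Then a graph of radius $s\in[\delta,2\delta]$ at $(x,P)$, with $|\varphi(0)|\leq\delta$ and $\lip\varphi\leq\delta^{1/2}$, contains a graph of radius $s/2$ at $(\tilde x,\tilde P)$ with
$$
|\tilde\varphi(0)-\varphi(0)|\leq\delta^2\quad\mbox{ and }\quad\lip\tilde\varphi\leq\lip\varphi+\delta^2.
$$
This follows from the Lipschitz inverse function theorem, because the new coordinate $\tilde P(x+w+\varphi(w)-\tilde x)$ differs from $w$ by a map of size $O(K\delta^3)$ and Lipschitz constant $O(\delta^3)$.

A {\em label} is a quadruple $\alpha=(Z,Z',z,\xi)$, where $Z$ and $Z'$ are cells, $z\in\N_k$, and $\xi$ belongs to a fixed $\delta^{3/2}$-dense subset of the ball of radius $\delta$ in $\R^{\bar d}$. We arrange that there are at most $\delta^{-C_0}$ labels, with $C_0$ depending only on $\bar d$. A $k$-segment {\em has label} $\alpha$ if
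$$
(x_0,P_0)\in Z,\qquad(x_n,P_n)\in Z',\qquad|x_i-z|>3\rho\quad(0\leq i<n).
$$
Here $z$ marks a place to be avoided, and $\xi$, which imposes no condition, is the offset to be corrected.

Fix a layer of level $k$ and a $k$-segment of the corresponding $\hat g$ with label $\alpha$. A center touches the segment if it touches some $x_i$ with $0\leq i<n$. At most $Cn$ centers do so. A center $c$ is {\em private} for the segment if $|G(x_t)-c|\leq\rho$ for some $t<n$ and $c$ touches no other $x_i$, $i<n$. In that case the map
$$
\Phi(y,v)=\hat g\circ G^{-1}\circ\tau_{c,\rho,v}\circ G\circ\pi(y)
$$
has uniformly bounded $C^2$ norm for $|y-x_t|\leq\delta^{0.9}$ and $|v|\leq\delta^{1-\theta}$, since there $\tau_{c,\rho,v}$ is a translation. Moreover, $S=\partial_v\Phi(x_t,0)$ is an isomorphism onto $T_{x_{t+1}}M$, with $S$ and $S^{-1}$ uniformly bounded. Define
$$
v^*=-S^{-1}T_{t+1,0}Q_0\xi,\qquad\mbox{so that}\qquad|v^*|\leq CK\delta\leq\tfrac12\delta^{1-\theta}.
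$$
We call the segment {\em free} if no active center touches it. We call it {\em successful} for $\alpha$ if exactly one active center $c$ touches it, this center is private, and $|v_c-v^*|\leq\delta^{1+2\theta}$.

\begin{lemma}
\label{l3}
Almost surely, for every $q$, all large $k$, every layer of level $k$ and every label $\alpha$, one of the following holds for the $k$-segments of $\hat g$ with length $qk$ and label $\alpha$.
\begin{enumerate}
\item[(i)] One of them is successful for $\alpha$.
\item[(ii)] There is $H\subset\N_k$ with $\#H\leq\delta^{-6d\theta}$ containing all the private centers of the free ones.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on all the other layers. This fixes $\hat g$, $G$ and the family of segments under consideration. (The event in question is a Boolean combination of analytic sets, so Fubini's theorem applies.) We examine centers in rounds. In each round we select a segment which is touched by no center already known to be active and has a private center $c$ not yet examined. Then we examine all the centers touching it. If there is no such segment we stop.

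Whatever happened before, the selected segment is successful with probability at least
$$
\delta^\theta\left(\frac{\delta^{1+2\theta}}{\delta^{1-\theta}}\right)^d(1-\delta^\theta)^{Cn}\geq\delta^{4d\theta},\qquad n=qk.
$$
So, the probability of completing $\lceil\delta^{-5d\theta}\rceil$ rounds without success is at most $\exp(-\delta^{-d\theta})$. If we stop earlier, the set $H$ of examined centers has at most $Cn\delta^{-5d\theta}\leq\delta^{-6d\theta}$ elements. It satisfies (ii), since a free segment with a private center outside $H$ could still be selected. Finally, $k\delta^{-C_0}\exp(-\delta^{-d\theta})$ is summable in $k$, and the Borel--Cantelli lemma applies.
\end{proof}

A successful segment carries a disk to a disk with a much smaller offset.

\begin{lemma}
\label{l4}
Fix $q$, let $k$ be large and $n=qk$. Suppose that, for some layer of level $k$, there is a segment of length $n$ which is successful for $(Z,Z',z,\xi)$. Let $(x,P)\in Z$ and $(x',P')\in Z'$ satisfy $\|P\|,\|P'\|\leq K$, and let $\Delta$ be a $k$-disk at $(x,P)$ whose offset is within $\delta^{3/2}$ of $\xi$. Then there is a $k^+$-disk at $(x',P')$ all of whose points have the form $g^n(y)$ with $y\in\Delta$ and $|g^i(y)-z|>2\rho$ for $0\leq i<n$.
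\end{lemma}

\begin{proof}
Let $(x_i,P_i)$ be the segment, $c$ its active center and $t$ the time at which $c$ touches it. By a change of base, $\Delta$ contains a graph of radius $\delta/2$ at $(x_0,P_0)$ given by a map $\varphi$ with
$$
\lip\varphi\leq2\delta^{1/2}\quad\mbox{ and }\quad|\varphi-\xi|\leq3\delta^{3/2}.
$$
Composing with the radial retraction we extend $\varphi$ to $\im P_0$ with the same bounds.

Put $\Phi_i=\hat g\circ\pi$ for $i\neq t$ and $\Phi_t=\Phi(\cdot,v_c)$. Since no other active center touches the segment, $g=\Phi_i$ on $B(x_i,\delta^{0.9})$ for every $i<n$. For $|\zeta|\leq\delta^{0.9}$ write
$$
\Phi_i(x_i+\zeta)=x_{i+1}+T_i\zeta+r_i(\zeta).
$$
By Taylor's formula and the choice of $v^*$ we have $\lip r_i\leq C\delta^{0.9}$ for all $i$ and
\begin{equation}
\label{eq3}
r_i=O(\delta^{1.8})\quad(i\neq t),\qquad r_t=-T_{t+1,0}Q_0\xi+O(\delta^{1+2\theta}).
\end{equation}

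Given $b\in\im P_n$ with $|b|\leq\delta$, consider the following system for $\zeta_0,\dots,\zeta_n$:
\begin{equation}
\label{eq4}
\begin{split}
\zeta_i={}&T_{i,0}\,\varphi(P_0\zeta_0)+\sum_{0\leq j<i}T_{i,j+1}Q_{j+1}r_j(\zeta_j)\\
&+T_{n,i}^{-1}b-\sum_{i\leq j<n}T_{j+1,i}^{-1}P_{j+1}r_j(\zeta_j).
\end{split}
\end{equation}
We use (\ref{eq2}), $n\leq K$ and $K\leq\delta^{-1/8000}$. On the set $\max|\zeta_i|\leq\delta^{0.9}$ the right-hand side has size $O(K^3\delta)\leq\delta^{0.9}$ and Lipschitz constant $O(K^2\delta^{1/2})\leq1/2$. Thus (\ref{eq4}) has a unique solution in this set, which is a $2K$-Lipschitz function of $b$. The points $y_i=x_i+\zeta_i$ satisfy
$$
y_{i+1}=\Phi_i(y_i),\qquad Q_0\zeta_0=\varphi(P_0\zeta_0),\qquad P_n\zeta_n=b.
$$

The main term of $r_t$ in (\ref{eq3}) lies in $\ker P_{t+1}$. Then (\ref{eq4}) with $i=0$ gives
$$
|P_0\zeta_0|\leq\delta^2+CK\delta^{1+2\theta}+CK^2\delta^{1.8}<\delta/2.
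$$
Hence $y_0\in\Delta\subset M$ and $y_i=g^i(y_0)$. Also $|y_i-z|>3\rho-\delta^{0.9}>2\rho$ for $i<n$. In (\ref{eq4}) with $i=n$, the main term of $r_t$ contributes $-T_{n,0}Q_0\xi$, and so
$$
|Q_n\zeta_n|\leq K|\varphi(P_0\zeta_0)-\xi|+CK\delta^{1+2\theta}+CK^2\delta^{1.8}\leq\delta^{1+3\theta/2}.
$$
The same two equations show that $b\mapsto P_0\zeta_0$ has Lipschitz constant at most $\delta+CK^3\delta^{0.9}\leq\delta^{0.8}$, and then that $b\mapsto Q_n\zeta_n$ has Lipschitz constant at most $2K\delta^{1.3}+CK^3\delta^{0.9}\leq\delta^{0.8}$.

Therefore the points $y_n$ form a graph of radius $\delta$ at $(x_n,P_n)$. After a change of base to $(x',P')$ we get a graph of radius $\delta/2\geq\delta_{k^+}$, with offset of norm at most $\delta^{1+\theta}\leq\delta_{k^+}$ and Lipschitz constant at most $2\delta^{0.8}\leq\delta_{k^+}^{1/2}$. It contains the required disk.
\end{proof}

In the next two lemmas $g$ is any outcome for which Lemmas \ref{l2} and \ref{l3} hold for all $q$, and $\mu$ is any ergodic measure of $g$ with $h(g,\mu)>a$. We take $P(x)$, $\lambda$ and $\A$ from Lemma \ref{l1}, and a disk at $x$ means a disk at $(x,P(x))$. Put
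$$
t_k=\lfloor k/(2\ell)\rfloor\quad\mbox{ and }\quad\beta=a/(3\ell).
$$
We say that $x$ is {\em $k$-regular} if
$$
B(x,\rho_k^{1/2})\subset\A^{t_k}(x)\quad\mbox{ and }\quad|g^i(x)-x|\geq\rho_k^{1/2}\quad(0<|i|\leq e^{\beta k}).
$$
By Lemma \ref{l1}(c), the measure of the set of $k$-regular points tends to $1$. Positive entropy now allows us to discard the second alternative in Lemma \ref{l3}.

\begin{lemma}
\label{l5}
There are $q\in\mathbb{N}$ and sets $\Gamma_k$ with $\mu(\Gamma_k)\to1$ having the following property. Let $n=qk$ and $x\in\Gamma_k$, let $\Delta$ be a $k$-disk at $x$, and let $z\in M$ satisfy $|g^i(x)-z|>4\rho_k$ for $0\leq i<n$. Then there is a $k^+$-disk at $g^n(x)$ all of whose points have the form $g^n(y)$ with $y\in\Delta$ and $|g^i(y)-z|>\rho_k$ for $0\leq i<n$.
\end{lemma}

\begin{proof}
Choose $q$ such that $\lambda q>R+2$ and $aq/2>C_0(R+2)$. By Lemma \ref{l2} there is a layer of level $k$ such that the points whose first $n$ iterates are touched by one of its active centers have measure at most $J/k$. We fix this layer. Let $Y_k$ be the set of points $x$ such that
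\begin{itemize}
\item the orbit $x_i=g^i(x)$, $0\leq i\leq n$, with the projections $P(x_i)$, is a free $k$-segment of $\hat g$;
\item $\mu(\A^n(x))\leq e^{-an}$;
\item at most $\gamma_kn$ of the points $x_0,\dots,x_{n-1}$ fail to be $k$-regular.
\end{itemize}
If $\gamma_k\to0$ slowly enough, then $\mu(Y_k)\to1$. For the first condition this follows from the choice of the layer and Lemma \ref{l1}(a) with $\varepsilon$ small. For the second it follows from Lemma \ref{l1}(c), and for the third from Markov's inequality.

Let $\alpha$ be a label with no successful segment, let $H$ be given by Lemma \ref{l3}, and let $Y_k(\alpha)$ be the set of $x\in Y_k$ whose segment has label $\alpha$. We claim that
\begin{equation}
\label{eq5}
\mu(Y_k(\alpha))\leq e^{-an/2}.
\end{equation}
Take $x\in Y_k(\alpha)$ and $t<n$ such that $x_t$ is $k$-regular. Choose a center $c$ with $|G(x_t)-c|\leq\rho$. If $c$ touched another $x_i$ we would have $|x_i-x_t|\leq14\rho<\rho^{1/2}$, which is impossible. So $c$ is private, and hence $c\in H$. Moreover $|G^{-1}(c)-x_t|\leq2\rho$, so that $\A^{t_k}(x_t)=\A^{t_k}(G^{-1}(c))$.

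We can therefore encode $\A^n(x)$ as follows, starting at $t=0$. If $x_t$ is $k$-regular we record $c\in H$ and advance $t_k$ steps. Otherwise we record $t$ and $\A(x_t)$ and advance one step. The records of the second kind can be chosen in $e^{o(n)}$ ways, since $\gamma_k\to0$. Those of the first kind can be chosen in at most $(\#H+1)^{n/t_k+1}$ ways. As
$$
\log\#H\leq6d\theta(R+2)k=0.06\,ak/\ell,
$$
the logarithm of the number of codes is at most $(0.12+0.06+o(1))an\leq an/2$. Each of the corresponding atoms has measure at most $e^{-an}$, and (\ref{eq5}) follows.

Let $\Gamma_k$ be $Y_k$ minus the union of these sets $Y_k(\alpha)$. By the choice of $q$ we have $\delta^{-C_0}e^{-an/2}\to0$, so $\mu(\Gamma_k)\to1$. Now take $x$, $\Delta$ and $z$ as in the statement. Choose $\tilde z\in\N_k$ within $\rho$ of $z$, and $\xi$ within $\delta^{3/2}$ of the offset of $\Delta$. Together with the cells of $(x,P(x))$ and $(x_n,P(x_n))$ they form a label of the segment of $x$. This label has a successful segment because $x\in\Gamma_k$, and Lemma \ref{l4} gives the result.
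\end{proof}

Applying this lemma several times in a row we obtain returns which are much closer than any intermediate iterate.

\begin{lemma}
\label{l6}
For every neighborhood $\mathcal{O}$ of $\mu$ there are arbitrarily large integers $k_*$ for which one can find $z,w\in M$ and $m\geq1$ satisfying
\begin{equation}
\label{eq6}
|w-z|<2\delta_{k_*},\quad|g^m(w)-z|<2\delta_{k_*},\quad|g^i(w)-z|>\rho_{k_*}\quad(0<i<m),
\end{equation}
and such that the measure equidistributed on $w,\dots,g^{m-1}(w)$ lies in $\mathcal{O}$.
\end{lemma}

\begin{proof}
Fix an integer $p$ with $\beta(1+\theta)^p>C_0(R+2)+1$. For large $k$ define
$$
k_1=k,\qquad k_{i+1}=k_i^+,\qquad k_*=k_{p+1},\qquad N_i=q(k_1+\cdots+k_i),\qquad N=N_p,
$$
with $N_0=0$. Then $k_*/k\to(1+\theta)^p$ and $N=O(k)$. Fix a set $X$ with $\mu(X)>3/4$ on which $P$ is bounded, Lemma \ref{l1}(b) is uniform, and the empirical measures converge uniformly to $\mu$. Consider the points $x\in X$ such that $g^{N_{i-1}}(x)\in\Gamma_{k_i}$ for $1\leq i\leq p$ and $g^N(x)$ is $k_i$-regular for $1\leq i\leq p+1$. Since $p$ is fixed, they have measure at least $1/2$ for $k$ large.

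Sort these points according to the cell of $(x,P(x))$ and to a center of $\N_k$ nearest to $g^N(x)$. There are at most $\delta_k^{-C_0}$ classes, so one of them has measure at least $\delta_k^{C_0}/2$. By Poincar\'e's argument for $g^{k^2}$, this class contains two points $x$ and $x'=g^m(x)$ with
$$
k^2\leq m\leq3k^2\delta_k^{-C_0}<e^{\beta k_*}.
$$
Put $z=g^N(x)$. Notice that $|g^N(x')-z|\leq2\rho_k$.

The manifold $W^u_{loc}(x')$ contains a graph of radius $2\delta_k$ at $(x',P(x'))$ with zero offset and Lipschitz constant $O(\delta_k^{3/4})$. By a change of base this graph contains a $k$-disk $\Delta$ at $x$. Since $z$ is $k_i$-regular we have $|g^j(x)-z|>4\rho_{k_i}$ for $0\leq j<N$ and every $i$. We can thus apply Lemma \ref{l5} successively at the points $g^{N_{i-1}}(x)$, $1\leq i\leq p$, ending with a $k_*$-disk at $z$. Its central point provides $y\in\Delta$ such that
$$
|g^N(y)-z|\leq\delta_{k_*}\quad\mbox{ and }\quad|g^j(y)-z|>\rho_{k_*}\quad(0\leq j<N).
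$$

Define $w=g^{-(m-N)}(y)$, so that $g^m(w)=g^N(y)$. As $y\in W^u_{loc}(x')$,
\begin{equation}
\label{eq7}
|g^{-j}(y)-g^{-j}(x')|\leq C\delta_ke^{-\lambda j},\quad\quad\forall j\geq0.
\end{equation}
Taking $j=m-N\geq k^2/2$ we get $|w-z|<\delta_{k_*}$. It remains to consider the points $g^{-j}(y)$ with $0<j<m-N$. If $j\leq k^2/2$, the $k$-regularity of $g^N(x')$ gives $|g^{-j}(x')-g^N(x')|\geq\rho_k^{1/2}$, whence
$$
|g^{-j}(y)-z|\geq\rho_k^{1/2}-2\rho_k-C\delta_k>\rho_{k_*}.
$$
If $j>k^2/2$, then $g^{-j}(x')=g^{m-N-j}(z)$ with $0<m-N-j<e^{\beta k_*}$, and the $k_*$-regularity of $z$ gives
$$
|g^{-j}(y)-z|\geq\rho_{k_*}^{1/2}-Ce^{-\lambda k^2/2}>\rho_{k_*}.
$$
This proves (\ref{eq6}). By (\ref{eq7}), the first $m-N$ iterates of $w$ are $C\delta_k$-close to $g^N(x),\dots,g^{m-1}(x)$. Since $N/m\to0$ and $x\in X$, the measure equidistributed on $w,\dots,g^{m-1}(w)$ tends to $\mu$ as $k\to\infty$.
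\end{proof}

We are ready for the proof of the main result. The point which remains is that, generically, entropy survives the random perturbation.

\begin{proof}[Proof of the Theorem]
For $\eta>0$ and an invariant measure $\nu$ of a homeomorphism $F$, let $h_\eta(F,\nu)$ be the average of the entropies of the partitions of $M$ given by the translates of the cubical grid of side $\eta$. Clearly $h_\eta(F,\nu)\leq h(F,\nu)$, and $h_\eta(F,\nu)\to h(F,\nu)$ as $\eta\to0$. Moreover, $h_\eta$ is upper semicontinuous in $(F,\nu)$ for the uniform and weak* topologies. Indeed, it is the infimum over $n$ of $1/n$ times the averaged entropy of the $n$-th dynamical refinement. This average is continuous by dominated convergence, because the walls of almost every translate have zero $\nu$-measure.

Fix a countable basis $\{\mathcal{O}_i\}$ of the space of measures. For rational $\eta,a\in(0,1)$ let $\mathcal{C}(\eta,a,i)$ be the set of $f\in\D^r$ having an invariant measure $\nu\in\overline{\mathcal{O}_i}$ with $h_\eta(f,\nu)\geq2a$. This set is closed. Let $\mathcal{U}(i)$ be the set of $f\in\D^r$ having a periodic measure in $\mathcal{O}_i$ whose orbit is nondegenerate, i.e., does not have $1$ as a multiplier. This set is open. The boundaries of all these sets are closed and nowhere dense, so a $C^r$-generic $f$ belongs to none of them.

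Take such an $f$ and an ergodic measure $\mu$ with $h(f,\mu)>0$. Choose $\eta$ and $a$ with $h_\eta(f,\mu)\geq2a$, and neighborhoods $\mathcal{O}_{i_n}$ shrinking to $\mu$. Since $f\in\mathcal{C}(\eta,a,i_n)$ is not a boundary point, there are open neighborhoods $\mathcal{V}_n\subset\mathcal{C}(\eta,a,i_n)$ shrinking to $f$.

For each $n$ we carry out the random construction. If $r<\infty$ we take $R=r$. If $r=\infty$ we take $R$ such that $\mathcal{V}_n$ contains all the elements of $\D^\infty$ which are sufficiently $C^R$ close to $f$. We choose $k_0$ so large that $\mathcal{V}_n$ contains all the truncations, as well as their compositions with any element of $\D^\infty$ in a fixed $C^R$ neighborhood of the identity. Let $g_n$ be an outcome satisfying Lemmas \ref{l2} and \ref{l3}. Then $g_n\to f$ uniformly. By upper semicontinuity along its truncations, $g_n$ has an invariant measure $\nu_n\in\overline{\mathcal{O}_{i_n}}$ with $h(g_n,\nu_n)\geq2a$.

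Any limit of the ergodic decompositions of the $\nu_n$ is carried by the $f$-invariant measures and has barycenter $\mu$. As $\mu$ is ergodic, these decompositions converge to the Dirac mass at $\mu$. On the other hand, the entropies of the components are at most $d\log L$, so those with entropy larger than $a$ have weight at least $a/(d\log L)$. Consequently there are ergodic measures $\mu_n\to\mu$ of $g_n$ with $h(g_n,\mu_n)>a$.

Now let $\mathcal{O}_i$ contain $\mu$, and take $n$ so large that $\mu_n\in\mathcal{O}_i$. Apply Lemma \ref{l6} to $g_n$, $\mu_n$ and $\mathcal{O}_i$. Its conclusions are open conditions on finitely many iterates, so they also hold for some truncation $f'$ of $g_n$. By (\ref{eq6}) there is $v$ with $|v|=O(\delta_{k_*})$ such that $\tau=\tau_{z,\rho_{k_*}/4,v}$ sends $f'^m(w)$ to $w$ and fixes $f'^j(w)$ for $0<j<m$. Therefore $w$ is periodic for $\tau\circ f'$ and its periodic measure lies in $\mathcal{O}_i$. By (\ref{eq1}),
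$$
d_{C^R}(\tau,id)=O(\delta_{k_*}\rho_{k_*}^{-R})=O(\rho_{k_*}^2),
$$
so $\tau\circ f'\in\mathcal{V}_n$ if $k_*$ is large. We can make the orbit nondegenerate, without leaving $\mathcal{V}_n$, by composing with a local diffeomorphism in $\D^\infty$ which fixes the orbit and has a suitable derivative at $w$ close to the identity.

Thus $\mathcal{U}(i)$ meets $\mathcal{V}_n$ for all large $n$, that is, $f$ is in the closure of $\mathcal{U}(i)$. Since $f$ is not in its boundary, $f\in\mathcal{U}(i)$. Hence every neighborhood of $\mu$ contains a periodic measure of $f$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $f$ be as in the Theorem. The support of a limit of periodic measures is contained in the closure of the periodic points. In the conservative cases, Pesin's entropy formula \cite{bp} and Ruelle's inequality imply that almost every ergodic component of the volume has entropy equal to the sum of its positive exponents. Almost every point lies in the support of its component, and this proves the first assertion of (1). If there is a dominated splitting over $M$, the exponents at almost every point add up to zero and are not all equal. So one of them is positive and the periodic points are dense.

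Having a dominated splitting over $M$ is an open condition. In the situation of (2) we can therefore approximate $f$ by a diffeomorphism with dense periodic points. Conjugating it by a map $\tau_{x,\rho,v}$, with $\rho$ fixed and $v$ arbitrarily small, we move one of them to $x$.

Finally, let $\Lambda$ be as in (3). The backward orbit of a point in a strong unstable manifold of $\Lambda$ approaches $\Lambda$. By Lyapunov stability the point lies in every neighborhood of $\Lambda$, so $\Lambda$ contains its strong unstable manifolds. Two points of a small strong unstable disk whose first $n$ iterates remain close are exponentially close in $n$. Hence $f|\Lambda$ has positive topological entropy and $\Lambda$ carries an ergodic measure with positive entropy. This measure is not periodic, so by the Theorem it is the limit of the measures on infinitely many distinct periodic orbits. These orbits come arbitrarily close to $\Lambda$. By Lyapunov stability once more, all but finitely many of them are contained in any given neighborhood of $\Lambda$.
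\end{proof}

\end{document}
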